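# A proof of the heat flow conjectures of Hall and Ho

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hall and Ho conjectured that the heat flow, applied to the characteristic polynomial of a random matrix, changes the limiting root distribution in the same way as a change in the covariance of the noise. We prove this for all initial matrices and all admissible covariances, both for additive Gaussian noise and for Brownian motion on GL(N,ℂ). We also obtain a rate of convergence and an extension to non-Gaussian entries. The main step is to show that every linear combination of minors of these random matrices is, on the exponential scale, as large as its L² norm. Finally, we prove Hall and Ho's conjectures for deterministic polynomials, at all complex times.

## 1. Introduction

### 1.1 The conjectures

For a polynomial $p$ of degree $N$, let $\mu_p$ be its empirical root measure. For $t\in\mathbb C$, the additive and multiplicative heat flows are

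$$
\mathcal H^+_t=\exp\Big(\frac t{2N}\partial_z^2\Big),\qquad 
\mathcal H^\times_t=\exp\Big(-\frac t{2N}\big(z^2\partial_z^2-(N-2)z\partial_z-N\big)\Big).
$$

Both preserve monic polynomials of degree $N$.

Fix $s>0$. For $|\zeta|\le s$, let $W_t$ be the Brownian motion in $M_N(\mathbb C)$ with

$$
dW_{ij}\,\overline{dW_{kl}}=\tfrac sN\delta_{ik}\delta_{jl}\,dt,\qquad dW_{ij}\,dW_{kl}=\tfrac\zeta N\delta_{il}\delta_{jk}\,dt .
$$

Let $(h_\alpha)$ be the Hermitian orthonormal basis consisting of the $E_{ii}$ and, for $i<j$, of $(E_{ij}+E_{ji})/\sqrt2$ and $\mathrm i(E_{ij}-E_{ji})/\sqrt2$. For each $t$,

$$
W_t=\sqrt{t/N}\,\sum_\alpha \xi_\alpha h_\alpha, \tag{1}
$$

where the $\xi_\alpha$ are independent centred Gaussians with $\mathbb E|\xi_\alpha|^2=s$ and $\mathbb E\xi_\alpha^2=\zeta$.

For $|\tau-s|\le s$ and a matrix $A=A_N$ independent of the noise, there are two models.

* **Additive:** $\zeta=s-\tau$, $\;Y_t=W_t$, and $M^\tau=A+Y_1$.
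* **Multiplicative:** $\zeta=\tau-s$, $\;dY_t=Y_t(dW_t+\frac\zeta2dt)$ with $Y_0=\mathbf 1$, and $M^\tau=AY_1$.

At $\tau=0$ the noise is a GUE matrix or unitary Brownian motion. At $\tau=s$ it is a Ginibre matrix or standard Brownian motion on $GL_N$. Using the flow that belongs to the model, put

$$
p^\tau(z)=\det(z-M^\tau),\qquad q=\mathcal H_{\tau-\tau_0}\,p^{\tau_0}.
$$

The *heat flow conjecture for random matrices* is [HH, Conjecture 2.3], together with its multiplicative analogue. It states that $\mu_q$ and $\mu_{p^\tau}$ have the same almost sure limit whenever $A_N$ converges in $*$-distribution.

The *heat flow conjecture for polynomials* [HH, Conjectures 1.4 and 1.8] concerns arbitrary polynomials whose limiting root measure has a Lipschitz Cauchy transform. Its assertions are contained in Theorem 4 below.

### 1.2 Previous results

Hall and Ho proved the identity $\mathbb E|q(z)|^2=\mathbb E|p^\tau(z)|^2$ and the convergence of holomorphic moments. These moments do not determine a planar measure.

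The best result I know for matrices is due to Assiotis [As]. He proved two families of additive cases:

1. $A_N$ is a scalar plus an elliptic Gaussian matrix, and the total covariances of both source and target are nondegenerate.
2. Up to a rotation and a shift, $A_N$ is bounded and Hermitian and the target $M^\tau$ is Hermitian. This includes the passage from Ginibre to the semicircle law.

These do not cover the passage from GUE to the circular law, planar targets with general $A_N$, or the multiplicative model. Assiotis also raises the question of universality.

The conjecture for polynomials was known for certain random polynomials. Hall, Ho, Jalowy and Kabluchko [HHJK] treated independent coefficients. Jalowy [J] proved the small-time push-forward formula for i.i.d. roots, also for non-compactly supported laws.

When $\tau=\tau_0$ there is no flow. Convergence of $\mu_{p^\tau}$ is then due to Śniady [Śn] for nondegenerate additive noise, and to Brailovskaya, Cook, Kemp and Parraud [BCKP] in the multiplicative model. We do not use these two theorems, and our argument reproves them.

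### 1.3 Results

Let $y_\tau$ be the limit in $*$-distribution of $Y_1$. It is an elliptic element, or a free multiplicative Brownian motion [BCC].

**Theorem 1.** *In either model, let $|\tau_0-s|\le s$ and $|\tau-s|\le s$.*

*(a) For every $A$, every $N\ge2$, $r\ge1$ and $\varphi\in C_c^2(\mathbb C)$,*

$$
\Big\|\int\varphi\,d\mu_q-\int\varphi\,d\mu_{p^\tau}\Big\|_{L^r}\le C_{s,r}\,\|\Delta\varphi\|_{L^1}\,N^{-1/3}\log N .
$$

*(b) Suppose $A_N$ converges almost surely in $*$-distribution to an element $a$ of a tracial von Neumann algebra. Then $\mu_q$ and $\mu_{p^\tau}$ converge weakly, almost surely, to the Brown measure of $a+y_\tau$, respectively $ay_\tau$, where $a$ and $y_\tau$ are free.*

For example, $\mathcal H_1^+$ takes the characteristic polynomial of a standard GUE matrix to a polynomial whose roots obey the circular law. Randomness is essential here. The scaled Hermite polynomials also have semicircular roots, but they flow to $z^N$.

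Theorem 1 follows from an estimate that is uniform over a large space of functions.

**Theorem 2.** *Let $f$ be any nonzero linear combination of minors, of any sizes, of an $N\times N$ matrix. In either model, for $N\ge2$ and $r\ge 1$,*

$$
\big\|\log|f(Y_1)|^2-\log\mathbb E|f(Y_1)|^2\big\|_{L^r}\le C_{s,r}\,N^{2/3}\log N .
$$

**Theorem 3.** *In the additive model, replace the noise in $M^{\tau_0}$ by $N^{-1/2}\sum\xi_\alpha h_\alpha$, where the $\xi_\alpha$ are independent copies of a variable $\xi$ with all moments finite and*

$$
\mathbb E\xi=0,\quad \mathbb E|\xi|^2=s,\quad \mathbb E\xi^2=s-\tau_0,\quad \sup_{\lambda\in\mathbb C}\mathbb E|\xi-\lambda|^{-1/2}<\infty .
$$

*If $\tau_0=s$, the $h_\alpha$ may instead be the matrix units. Then Theorem 1 holds with $N^{-1/8}$ in place of $N^{-1/3}$, and with constants that also depend on the law of $\xi$.*

The last condition on $\xi$ holds if $\operatorname{Re}\xi$ has a bounded density. Thus Theorem 3 applies to complex Wigner matrices and to i.i.d. matrices with such entries. It does not cover discrete entries.

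**Theorem 4.** *Let $p_N$ be any polynomials of degree $N$ with $\mu_{p_N}\to\mu_0$ weakly. Suppose $\mu_0$ is compactly supported and $m_0(z)=\int (z-w)^{-1}d\mu_0(w)$ is $L$-Lipschitz. Put $U_0(z)=\int\log|z-w|\,d\mu_0(w)$.*

*(a) For either flow and every $\tau\in\mathbb C$, the root measures of $\mathcal H_\tau p_N$ converge weakly to a compactly supported probability measure $\mu_\tau$ determined by $\mu_0$ and $\tau$. For $\mathcal H^+_\tau$ with $\tau\ne0$, its logarithmic potential is, almost everywhere,*

$$
\inf_\gamma\max_{w\in\gamma}\Big[U_0(w)-\operatorname{Re}\frac{(w-z)^2}{2\tau}\Big],
$$

*where $\gamma$ ranges over paths joining the two ends of the line $\sqrt\tau\,\mathbb R$ and following that line outside a compact set.*

*(b) Let $|\tau|<1/L$ for $\mathcal H^+$, and let $|\tau|$ be sufficiently small for $\mathcal H^\times$. Then $\mu_\tau$ is the push-forward of $\mu_0$ under*

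$$
T_\tau(w)=w-\tau m_0(w),\qquad\text{respectively}\qquad T_\tau(w)=w\,e^{\tau(wm_0(w)-1/2)} .
$$

*The function $S(z,\tau)=\int\log|z-w|^2d\mu_\tau(w)$ is $C^1$, has a globally Lipschitz $z$-gradient, and satisfies*

$$
\partial_\tau S=\tfrac12(\partial_zS)^2,\qquad\text{respectively}\qquad \partial_\tau S=-\tfrac12\big((z\partial_zS)^2-z\partial_zS\big).
$$

### 1.4 The method

The starting point is the idea of Kemp's paper [K], which builds on [DHK]; see also [Cé]. On finite-dimensional spaces of trace polynomials, the Laplacian is intertwined with an explicit operator that is a derivation up to $O(N^{-2})$. The heat semigroup is therefore almost multiplicative. On holomorphic functions it depends on only one parameter.

We carry this idea over to the span of the minors. The holomorphic part of the Laplacian becomes the heat flow on polynomials, which recovers Hall and Ho's second moment identity.

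The obstacle is that $q(z)$ is not given as the determinant of a tractable matrix, so Girko's Hermitization is unavailable. We replace it by a regularization $F_\eta$ of $|f|^2$, defined for every combination of minors $f$. For $u=N^{-1}\log F_\eta$, the defect in the Leibniz rule is $O(\eta^{-2}N^{-2})$. This is small enough that, for fixed $\eta$, the heat semigroup commutes with $u\mapsto e^{Nu}$ up to a bounded factor. The second moment then determines the typical size of $f$.

Section 6, which proves Theorem 4, is independent of this argument. It combines the mountain pass method [AR] with contour estimates in the spirit of Sjöstrand [Sj].

## 2. The Laplacian on minors

In Sections 2–4, constants $C$ depend only on $s$ and on the moment exponent $r$. We write $\|X\|_j$ for the unnormalized Schatten norms, $\|X\|$ for the operator norm, and $\operatorname{tr}$ for normalized traces.

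Let $G$ be the group $(M_N,+)$ or $GL_N$, according to the model, and let $o$ be its neutral element. Put

$$
M\bullet H=M+H\quad\text{or}\quad M\bullet H=M(\mathbf 1+H),\qquad D_Xf(M)=\tfrac d{dt}\big|_{t=0}f(M\bullet tX),\qquad D_{ij}=D_{E_{ij}} .
$$

Let $\mathcal V=\bigoplus_{k=0}^N\mathcal V^k$, where $\mathcal V^k$ is spanned by the minors $[I,J](H)=\det H_{I,J}$ with $|I|=|J|=k$. The empty minor is $1$. Declare the minors to be orthonormal. By the Laplace and Cauchy–Binet formulas, $\mathcal V$ is stable under substitutions $H\mapsto B_0+B_1HB_2$, and unitary conjugation of $H$ is an isometry of $\mathcal V$.

### 2.1 The regularization

Let $f\in\mathcal V$. The function $f_M(H)=f(M\bullet H)$ belongs to $\mathcal V$. Let $\Psi_k(M)\in\mathcal V^k$ be its part of degree $k$, and define

$$
F_\eta(M)=\sum_{k=0}^N\eta^{2k}\|\Psi_k(M)\|^2 .
$$

Then $F_0=|f|^2$. If $f\neq0$ and $\eta>0$, then $F_\eta>0$ on $G$. Each coordinate of $\Psi_k$ is a fixed finite linear combination of functions $M\mapsto f(M\bullet H)$, so it belongs to $\mathcal V$.

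For $g\in\mathcal V$, put $(\mathsf a_Xg)(H)=g'(H)[X]$. Put $(\mathsf b_Xg)(H)=g'(H)[XH]$ in the multiplicative model and $\mathsf b_X=0$ in the additive model. Differentiating $f((M\bullet tX)\bullet H)$ gives

$$
D_X\Psi_k=\mathsf a_X\Psi_{k+1}+\mathsf b_X\Psi_k,\qquad \Psi_{N+1}=0. \tag{2}
$$

The operator $\mathsf a_{E_{ij}}$ sends $[I,J]$ to $\pm[I\setminus i,J\setminus j]$ if $i\in I$ and $j\in J$, and to $0$ otherwise. In the multiplicative model, $\mathsf b_{E_{ij}}$ sends $[I,J]$ to $\pm[(I\setminus i)\cup j,J]$ if $i\in I$ and $j\notin I\setminus i$, and to $0$ otherwise. In both cases, distinct surviving minors have orthogonal images. Hence for $g\in\mathcal V^k$,

$$
\sum_{i,j}\|\mathsf a_{E_{ij}}g\|^2=k^2\|g\|^2,\qquad \sum_{i,j}\|\mathsf b_{E_{ij}}g\|^2\le N^2\|g\|^2 . \tag{3}
$$

Both $\mathsf a_X$ and $\mathsf b_X$ have norm at most $1$ when $X=E_{11}$. By unitary conjugation, the same holds when $X$ is any rank-one orthogonal projection. Splitting $X$ into two Hermitian parts gives $\|\mathsf a_X\|,\|\mathsf b_X\|\le2\|X\|_1$ in general.

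The vector $\Psi^\eta=\sum\eta^k\Psi_k$ satisfies $F_\eta=\|\Psi^\eta\|^2$. By (2), $D_X\Psi^\eta=(\eta^{-1}\mathsf a_X+\mathsf b_X)\Psi^\eta$. So for $0<\eta\le1$ and $j\ge1$,

$$
|D_{X_1}\cdots D_{X_j}\log F_\eta|\le C_j\,\eta^{-j}\,\|X_1\|_1\cdots\|X_j\|_1\quad\text{on }G. \tag{4}
$$

The constants do not depend on $f$ or $N$.

### 2.2 The intertwining formula

For $f\in\mathcal V$, Itô's formula reads

$$
df(Y_t)=\sum_{i,j}D_{ij}f\,dW_{ij}+\frac\zeta2\,\Omega f\,dt,\qquad \Omega=\frac1N\sum_{i,j}D_{ij}D_{ji}.
$$

Write $\partial_{ij}$ for the derivative in the entry $(i,j)$. By antisymmetry of determinants, $\partial_{ij}\partial_{ji}=-\partial_{ii}\partial_{jj}$ on $\mathcal V$. In the additive model this gives $\Omega=-\frac1ND_{\mathbf 1}^2$.

In the multiplicative model, $D_{ij}D_{ji}f(M)=(\partial_{ij}\partial_{ji}+\partial_{ii})f_M(0)$. For $f\in\mathcal V^k$ we have $f_M(t\mathbf 1)=(1+t)^kf(M)$. Hence $\Omega$ acts on $\mathcal V^k$ as the scalar $k(N-k+1)/N$.

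In both models, $\Omega$ therefore commutes on $\mathcal V$ with the substitutions $f\mapsto f(\,\cdot\bullet H)$. So it commutes with each $D_{ij}$ and with taking coordinates of $\Psi_k$.

Let $\chi_z(Y)=\det(z-A-Y)$ or $\det(z-AY)$, for deterministic $A$. Then

$$
\mathcal H_{\tau-\tau_0}\chi_z=e^{(\zeta-\zeta_0)\Omega/2}\chi_z, \tag{5}
$$

where $\mathcal H$ acts in $z$, $\Omega$ acts in $Y$, and $\zeta_0$ corresponds to $\tau_0$. In the additive model this holds because $D_{\mathbf 1}\chi_z=-\partial_z\chi_z$. In the multiplicative model, the coefficient of $z^{N-k}$ lies in $\mathcal V^k$, and $\mathcal H^\times_t$ multiplies $z^{N-k}$ by $e^{tk(N-k+1)/2N}$.

On the finite-dimensional space $\mathcal V\otimes\overline{\mathcal V}$, the generator of $Y_t$ is

$$
s\Gamma+\tfrac\zeta2\Omega+\tfrac{\bar\zeta}2\bar\Omega,\qquad \Gamma(f\bar g)=\frac1N\sum_{i,j}D_{ij}f\,\overline{D_{ij}g}.
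$$

The three terms commute. Consequently

$$
\mathbb E|f(Y_1)|^2=n_g(s),\qquad g=e^{\zeta\Omega/2}f, \tag{6}
$$

where

$$
n_g(u)=\big(e^{u\Gamma}|g|^2\big)(o)=\sum_{l\ge0}\frac{u^l}{l!\,N^l}\sum_{i_1,j_1,\dots,i_l,j_l}|D_{i_1j_1}\cdots D_{i_lj_l}g(o)|^2 .
$$

This is the Taylor expansion of the heat kernel norm, as in [Dr]. Its coefficients are nonnegative.

## 3. Proof of Theorem 2

Fix $f\in\mathcal V\setminus\{0\}$. We first show that the regularization has little effect on the second moment.

**Lemma 5.** *For $\eta>0$, we have $0<\mathbb E|f(Y_1)|^2\le\mathbb EF_\eta(Y_1)\le e^{CN\eta}\,\mathbb E|f(Y_1)|^2$.*

*Proof.* Take any $g\in\mathcal V\setminus\{0\}$, form its vectors $\Psi_k$, and put $t_k(u)=(e^{u\Gamma}\|\Psi_k\|^2)(o)$. Thus $t_0=n_g$.

Take $X=E_{ij}$ in (2), apply a word in the operators $D$, and evaluate at $o$. Squaring, summing and using (3) gives two inequalities between power series, valid coefficient by coefficient:

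$$
(k+1)^2t_{k+1}\le 2N(t_k'+Nt_k),\qquad t_k'\le2N(t_{k+1}+t_k). \tag{7}
$$

Iterating the first gives $k!^2\,t_k(0)\le(2N)^k[(\partial_u+N)^kt_0](0)$. Since $t_0$ has nonnegative coefficients, for $l\le N$ we have

$$
t_0^{(l)}(0)\le l!\,s^{-l}t_0(s)\le(N/s)^l\,t_0(s).
$$

Hence $t_k(0)\le (CN)^{2k}k!^{-2}t_0(s)$. So $T=\sum_kt_k$ satisfies $0<T(0)\le e^{CN}t_0(s)$. The second inequality in (7) gives $T'\le4NT$. Therefore

$$
t_0(es)\le T(es)\le e^{CN}t_0(s).
$$

The function $v\mapsto\log t_0(e^v)$ is convex, so this implies $n_g'(s)\le CN\,n_g(s)$.

This last bound holds for every $g\in\mathcal V$. Applied to each coordinate of $\Psi_k$, it gives $t_k'(s)\le CNt_k(s)$. Now (7) yields $t_k(s)\le(CN)^{2k}k!^{-2}t_0(s)$.

Finally take $g=e^{\zeta\Omega/2}f$. By (6) and the commutation properties of $\Omega$,

$$
\mathbb EF_\eta(Y_1)=\sum_k\eta^{2k}t_k(s)\le e^{2CN\eta}\,t_0(s),\qquad t_0(s)=\mathbb E|f(Y_1)|^2. \qquad\square
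$$

Put $\Lambda=\log\mathbb E|f(Y_1)|^2$.

**Lemma 6.** *For $0<\eta\le1$,*

$$
\|\log F_\eta(Y_1)-\Lambda\|_{L^r}\le C(N\eta+\eta^{-2}). \tag{8}
$$

*Proof.* We use the heat semigroup martingale, as in [LM] and [K]. Let $u=\log F_\eta$, and let $v_t(M)$ be the expectation of $u(Y_1)$ when the process starts from $M$ at time $t$. By (4) and the finiteness of all moments of $Y_t$ and its group inverse, $v$ is regular enough for Itô's formula. We claim that

$$
|D_Xv_t|\le C\eta^{-1}\sqrt N\,\|X\|_2 . \tag{9}
$$

In the additive model this follows from (4) and $\|X\|_1\le\sqrt N\|X\|_2$.

In the multiplicative model, $v_t(M)=\mathbb E\,u(MY)$ with $Y=Y_{1-t}$. So (4) and Hölder's inequality give

$$
|D_Xv_t|\le C\eta^{-1}\,\mathbb E\|Y^{-1}XY\|_1\le C\eta^{-1}\|X\|_2\,\mathbb E\big[\|Y^{-1}\|_4\|Y\|_4\big].
$$

Let $P_t=Y_tY_t^*$ and $\kappa=2(s+\operatorname{Re}\zeta)\in[0,4s]$. Then $dP=Y(dW+dW^*)Y^*+\frac\kappa2P\,dt$, and

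$$
\tfrac d{dt}\mathbb E\operatorname{tr}P^2=\kappa\,\mathbb E\operatorname{tr}P^2+\kappa\,\mathbb E(\operatorname{tr}P)^2\le8s\,\mathbb E\operatorname{tr}P^2 .
$$

So $\mathbb E\|Y_t\|_4^4\le e^{8s}N$ for $t\le1$. The process $(Y_t^{-1})^{\mathsf T}$ solves the same equation as $Y_t$, driven by $-W^{\mathsf T}$, and therefore has the same law. This proves (9).

Regard $M_N$ as a real Euclidean space with norm $\|\cdot\|_2$. The covariance of $W_1$ is at most $s/N$ times the identity. By (9), the martingale $v_t(Y_t)$ has total quadratic variation at most $C\eta^{-2}$. Hence

$$
\mathbb E\,e^{\lambda(u(Y_1)-\mathbb Eu(Y_1))}\le e^{C\lambda^2\eta^{-2}}\qquad(\lambda\in\mathbb R).
$$

It follows that $\|u(Y_1)-\mathbb Eu(Y_1)\|_{L^r}\le C/\eta$. Taking $\lambda=1$ also gives $0\le\log\mathbb EF_\eta(Y_1)-\mathbb Eu(Y_1)\le C\eta^{-2}$. Lemma 5 completes the proof. $\square$

To remove the regularization we need a substitute for the least singular value. Define

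$$
\sigma(M)=\inf\{\|H\|:\ f(M\bullet H)=0\}.
$$

Let $|I|=|J|=k$, and let $H$ be the matrix whose $(I,J)$ block is the identity and whose other entries vanish. The polynomial $t\mapsto f(M\bullet tH)$ has degree at most $k$ and constant term $f(M)$. It has no zero in $|t|<\sigma(M)$. Its coefficient of $t^k$ is the $[I,J]$ coordinate of $\Psi_k(M)$, which therefore has modulus at most $|f(M)|\sigma(M)^{-k}$. When $\sigma(M)>0$, summing gives

$$
F_\eta(M)\le|f(M)|^2\sum_k\binom Nk^2\Big(\frac\eta{\sigma(M)}\Big)^{2k}\le|f(M)|^2\,e^{2N\eta/\sigma(M)} . \tag{10}
$$

**Lemma 7.** *Let $\xi=(\xi_1,\dots,\xi_n)$ have independent complex coordinates with $\sup_{i,\lambda}\mathbb E|\xi_i-\lambda|^{-1/2}\le K$. For a nonzero polynomial $P$ of degree $d$ on $\mathbb C^n$,*

$$
\mathbb P\big(\operatorname{dist}(\xi,\{P=0\})\le\varepsilon\big)\le2Knd^2\sqrt\varepsilon .
$$

*Proof.* If $Q\neq0$ is a polynomial in one variable of degree at most $d$, partial fractions give $\mathbb E|Q'(\xi_i)/Q(\xi_i)|^{1/2}\le Kd$.

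The same bound holds for $(\|Q'\|/\|Q\|)^{1/2}$ when $Q$ is vector-valued. Indeed, let $\ell$ be a standard complex Gaussian linear functional. Then $\mathbb E_\ell\log|\ell Q'/\ell Q|=\log(\|Q'\|/\|Q\|)$, so Jensen's inequality gives $(\|Q'\|/\|Q\|)^{1/2}\le\mathbb E_\ell|\ell Q'/\ell Q|^{1/2}$.

Let $\rho_k$ be the Euclidean norm of the tensor of $k$-th derivatives of $P$ at $\xi$. It is almost surely positive for $k\le d$. Applying the vector-valued bound in each coordinate gives $\mathbb E(\rho_{k+1}/\rho_k)^{1/2}\le Knd$. So $R=\max_{k<d}\rho_{k+1}/\rho_k$ satisfies $\mathbb ER^{1/2}\le Knd^2$.

By Taylor's formula, $|P(\xi+h)-P(\xi)|\le|P(\xi)|(e^{R|h|}-1)$. A zero within distance $\varepsilon$ therefore forces $R\ge(\log2)/\varepsilon$. Apply Markov's inequality. $\square$

**Lemma 8.** *For $0<\delta\le1$, we have $\mathbb P(\sigma(Y_1)<\delta)\le CN^5\delta^{1/8}$.*

*Proof.* By (1) and Lemma 7, every nonzero $P\in\mathcal V$ satisfies

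$$
\mathbb P\big(\operatorname{dist}_{\|\cdot\|_2}(W_t,\{P=0\})\le\varepsilon\big)\le CN^4\big(\varepsilon\sqrt{N/t}\big)^{1/2}. \tag{11}
$$

In the additive model, take $P=f$, $t=1$ and $\varepsilon=\sqrt N\delta$.

In the multiplicative model we linearize the last increment, an idea taken from [BCKP]. Write $Y_1=Y_{1-\delta}Y'$ and $W'=W_1-W_{1-\delta}$. The pair $(Y',W')$ is independent of $Y_{1-\delta}$ and has the law of $(Y_\delta,W_\delta)$. Condition on $Y_{1-\delta}$ and take $P=f_{Y_{1-\delta}}\ne0$.

If $\sigma(Y_1)<\delta$, then $P$ vanishes at $Y'(\mathbf 1+H)-\mathbf 1$ for some $\|H\|<\delta$. The distance from this zero to $W'$ is at most

$$
Z=\|Y'-\mathbf 1-W'\|_2+\delta\|Y'\|_2 .
$$

We have $Y_\delta-\mathbf 1-W_\delta=\int_0^\delta(Y_t-\mathbf 1)\,dW_t+\frac\zeta2\int_0^\delta Y_t\,dt$. The Itô isometry gives first $\mathbb E\|Y_t-\mathbf 1\|_2^2\le CNt$, and then $\mathbb EZ^2\le CN\delta^2$. Thus $\mathbb P(Z>\delta^{3/4})\le CN\delta^{1/2}$. Now apply (11) with $t=\delta$ and $\varepsilon=\delta^{3/4}$. $\square$

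*Proof of Theorem 2.* The function $\ell(\eta)=\log F_\eta(Y_1)$ is nondecreasing and convex in $\log\eta$. Put

$$
\eta_0=N^{-1/3},\qquad\eta_1=\eta_0/e,\qquad\eta_2=\min(\eta_1,\sigma(Y_1)/N).
$$

By (10) and convexity,

$$
\ell(\eta_1)\ \ge\ \log|f(Y_1)|^2\ \ge\ \ell(\eta_2)-2\ \ge\ \ell(\eta_1)-\big(\ell(\eta_0)-\ell(\eta_1)\big)\log\frac{\eta_1}{\eta_2}-2 .
$$

By (8), both $\ell(\eta_0)-\Lambda$ and $\ell(\eta_1)-\Lambda$ have $L^{2r}$ norm at most $CN^{2/3}$. By Lemma 8, $\log(\eta_1/\eta_2)$ has $L^{2r}$ norm at most $C\log N$. The Cauchy–Schwarz inequality finishes the proof. $\square$

## 4. Proof of Theorem 1

**(a)** Condition on $A$. For $z\ne0$, both $\chi_z$ and $f_z=e^{(\zeta-\zeta_0)\Omega/2}\chi_z$ are nonzero elements of $\mathcal V$. By (5), $q(z)$ is $f_z$ evaluated at the noise with parameter $\tau_0$. By (6),

$$
h_N(z):=\frac1{2N}\log\mathbb E|q(z)|^2=\frac1{2N}\log\mathbb E|p^\tau(z)|^2 .
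$$

Let $P$ be either $q$ or $p^\tau$. Then $\int\varphi\,d\mu_P=\frac1{2\pi N}\int\Delta\varphi\,\log|P|$. Theorem 2 and Minkowski's inequality give

$$
\Big\|\int\varphi\,d\mu_P-\frac1{2\pi}\int h_N\,\Delta\varphi\Big\|_{L^r}\le C\|\Delta\varphi\|_{L^1}N^{-1/3}\log N . \tag{12}
$$

The bound is uniform in $A$, so (a) follows.

**(b)** By (12) with $r=4$ and the Borel–Cantelli lemma, the difference inside the norm tends to zero almost surely. It remains to find the limit of $h_N$ along a deterministic sequence $A_N\to a$.

Let $x=a+y_\tau$ or $x=ay_\tau$. The law of $Y_1$ is invariant under unitary conjugation, and $Y_1$ converges in $*$-distribution to $y_\tau$. By Voiculescu's asymptotic freeness theorem (see [Co]), the $*$-moments of $M=M^\tau$ converge in probability to those of $x$.

Take $f=\chi_z$ with $z\neq0$. Put $B=\mathbf 1$ in the additive model and $B=M$ in the multiplicative model. Then $f(Y_1\bullet H)=\det(z-M-BH)$. By Cauchy–Binet, its coordinates are, up to sign, the maximal minors of the $N\times2N$ matrix $(z-M\ \ B)$. Those of degree $k$ use $k$ columns of $B$. Applying Cauchy–Binet again,

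$$
F_\eta(Y_1)=\det\Theta_\eta,\qquad \Theta_\eta=(z-M)(z-M)^*+\eta^2BB^* .
$$

For $\eta\le1$ we have $\Theta_\eta\ge\frac12\eta^2\min(1,|z|^2)$. Let $\theta_\eta$ be the same expression with $x$ in place of $M$. Convergence of moments and this lower bound imply $\operatorname{tr}\log\Theta_\eta\to\operatorname{tr}\log\theta_\eta$ in probability. Hence (8) gives

$$
\limsup_{N\to\infty}|2h_N(z)-\operatorname{tr}\log\theta_\eta|\le C\eta .
$$

We have $\theta_0\le\theta_\eta\le\theta_0+\eta^2(1+\|x\|^2)$. So monotone convergence gives $\operatorname{tr}\log\theta_\eta\to2\operatorname{tr}\log|z-x|$ as $\eta\downarrow0$. Thus

$$
h_N(z)\to\operatorname{tr}\log|z-x|\qquad(z\ne0).
$$

By (8) with $\eta=1$, $2h_N(z)$ is within $C$ of $\mathbb E\operatorname{tr}\log\Theta_1$. The latter lies between $\log(\frac12\min(1,|z|^2))$ and $\log\mathbb E\operatorname{tr}\Theta_1$, and $\mathbb E\operatorname{tr}\Theta_1$ is locally bounded in $z$, uniformly in $N$. By dominated convergence, $h_N$ converges in $L^1_{\rm loc}$.

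The Brown measure of $x$ is by definition $\frac1{2\pi}\Delta\operatorname{tr}\log|z-x|$. Using a countable dense family of test functions, we obtain almost sure vague convergence of $\mu_q$ and $\mu_{p^\tau}$ to it. It is a probability measure, so the convergence is weak. $\square$

## 5. Proof of Theorem 3

Let $\widetilde Y$ be the new noise and $Y_1$ the Gaussian noise with the same covariance. Fix a nonzero $f\in\mathcal V$, put $u=\log F_\eta$, and keep the Gaussian value of $\Lambda$.

Replace the $N^2$ variables $\xi_\alpha$ by Gaussians one at a time, following Lindeberg. Their first two real moments agree, and $\|h_\alpha\|_1\le\sqrt2$. So (4) with $j=3$ gives

$$
|\mathbb Eu(\widetilde Y)-\mathbb Eu(Y_1)|\le CN^2(\eta\sqrt N)^{-3}.
$$

By (4) with $j=1$, replacing $\xi_\alpha$ by $\xi'_\alpha$ changes $u$ by at most $C|\xi_\alpha-\xi_\alpha'|/(\eta\sqrt N)$. Burkholder's inequality, applied to the $N^2$ martingale differences, gives $\|u(\widetilde Y)-\mathbb Eu(\widetilde Y)\|_{L^r}\le C\sqrt N/\eta$. Combining these bounds with (8),

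$$
\|\log F_\eta(\widetilde Y)-\Lambda\|_{L^r}\le C\big(N\eta+\sqrt N\,\eta^{-3}\big).
$$

The additive case of Lemma 8 used only Lemma 7, so it holds for $\widetilde Y$. Repeating the proof of Theorem 2 with $\eta_0=N^{-1/8}$ gives

$$
\|\log|f(\widetilde Y)|^2-\Lambda\|_{L^r}\le CN^{7/8}\log N .
$$

Thus (12) holds with the same $h_N$ and with $N^{-1/8}$ in place of $N^{-1/3}$. For the almost sure statement, take $r=16$. $\square$

## 6. Deterministic polynomials

We use three standard facts about a sequence $v_N$ of subharmonic functions on $\mathbb C$ that is locally uniformly bounded above.

* **(S1)** Either $v_N\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function.
* **(S2)** If $v_N\to v$ in $L^1_{\rm loc}$ with $v$ subharmonic, then $\limsup\sup_K(v_N-\psi)\le\sup_K(v-\psi)$ for compact $K$ and continuous $\psi$.
* **(S3)** In that case, the integral of $v_N$ over any line segment converges to that of $v$.

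The first two are [Hö, Theorem 4.1.9]. The third follows from the Riesz decomposition, because arclength on a segment has a continuous logarithmic potential.

Call a polygonal path *admissible* if it runs from $-\infty$ to $+\infty$ and follows the real axis outside a compact set.

**Proposition 9.** *Let $U:\mathbb C\to\mathbb R$ be $C^1$, with $m=2\partial_wU$ bounded and Lipschitz. Let $P_N$ be entire functions with $\frac1N\log|P_N(w)|\le C(1+|w|)$ and $\frac1N\log|P_N|\to U$ in $L^1_{\rm loc}$. Put*

$$
Q_N(z)=\sqrt{\frac N{2\pi}}\int_{\mathbb R}P_N(w)\,e^{-N(w-z)^2/2}\,dw,\qquad \phi_z(w)=U(w)-\tfrac12\operatorname{Re}(w-z)^2 .
$$

*Then $\frac1N\log|Q_N|$ converges in $L^1_{\rm loc}$ to $V(z)=\inf_\gamma\max_\gamma\phi_z$, the infimum being over admissible paths. For every $z$ there is a $w$ with $w-m(w)=z$ and $V(z)=U(w)-\frac12\operatorname{Re}m(w)^2$.*

*Proof.* Every admissible path crosses the vertical line through $z$, on which $\phi_z$ is bounded below. So $V$ is finite.

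By Cauchy's theorem, we may integrate over any admissible path. By (S2), $\frac1N\log|P_N|\le U+o(1)$ on compact sets, and the growth bound controls the tails. Hence $\frac1N\log|Q_N|$ is locally uniformly bounded above, and

$$
\limsup_N\tfrac1N\log|Q_N(z)|\le V(z). \tag{13}
$$

We now prove the matching lower bound at almost every $z$.

*Step 1: $V(z)$ is a critical value.* Put $T(w)=w-m(w)$. Then $|\nabla\phi_z(w)|=|T(w)-z|$, which tends to infinity with $w$. Let $c=V(z)$, and let $K$ be the compact set of critical points at level $c$. We claim:

$$
\text{for each open }O\supset K\text{, some admissible path lies in }\{\phi_z<c\}\cup O. \tag{14}
$$

Given $\varepsilon>0$, there is $b>0$ such that $|\nabla\phi_z|\ge b$ wherever $|\phi_z-c|\le b$ and $\operatorname{dist}(w,K)\ge\varepsilon$. Consider the vector field $-\nabla\phi_z/(1+|\nabla\phi_z|)$. Cut it off so that it is unchanged on $\{\phi_z\ge c-b\}$ and vanishes on $\{\phi_z\le c-2b\}$.

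Take a path whose maximum is sufficiently close to $c$, and let it flow for time $\varepsilon$. Its ends stay fixed. Each of its points finishes either below level $c$ or within $3\varepsilon$ of $K$. Polygonal approximation gives (14).

No admissible path lies entirely in $\{\phi_z<c\}$, so $K\ne\emptyset$. This proves the last assertion of the proposition.

*Step 2: generic $z$.* Call $w$ *regular* if $T$ is differentiable at $w$ with invertible derivative. By Rademacher's theorem and the area formula, almost every $z$ has only regular preimages. We show that, for almost every $z$, these preimages also have distinct critical values.

The critical value at $w$ is $\kappa(w)=U(w)-\frac12\operatorname{Re}m(w)^2$. At a regular $w$,

$$
\kappa(w_1)-\kappa(w)=\operatorname{Re}\big[m(w)(Tw_1-Tw)\big]+o(|Tw_1-Tw|)\qquad(w_1\to w).
$$

For open discs $B,B'$ with rational centres and radii, let $E_{B,B'}$ be the set of points that have one preimage in $B$ and one in $B'$ with equal values of $\kappa$.

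Suppose $z$ has regular preimages $w\ne w'$ with $\kappa(w)=\kappa(w')$. Then $m(w)-m(w')=w-w'\neq0$. For small enough $B\ni w$ and $B'\ni w'$, the set $E_{B,B'}$ therefore contains $z$ and lies in the cone

$$
\big\{z_1:\ |\operatorname{Re}[(w-w')(z_1-z)]|\le\tfrac12|w-w'|\,|z_1-z|\big\}.
$$

So $z$ belongs to one of countably many measurable sets without being a density point of it. By the Lebesgue density theorem, such $z$ form a null set.

Thus for almost every $z$, the set $K$ consists of a single regular point $w_0$. Fix such a $z$.

*Step 3: a good contour.* Diagonalize the Hessian at $w_0$. For some $|\omega|=1$ and nonzero reals $\alpha,\beta$ with $-\alpha\le\beta$,

$$
\psi(x+\mathrm iy):=\phi_z\big(w_0+\omega(x+\mathrm iy)\big)-c=-\alpha x^2+\beta y^2+o(x^2+y^2).
$$

The gradient has the corresponding expansion.

The function $\phi_z$ is subharmonic, so it has no strict local maximum, and $\beta>0$. The point $w_0$ is not a strict local minimum either. Otherwise, for a small disc $O$ around $w_0$, the path in (14) could not cross $\partial O$ and would lie in $\{\phi_z<c\}$. So $\alpha>0$.

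Let $O$ be the disc of small radius $r$ around $w_0$. We may assume that

$$
\psi(x+\mathrm iy)\le-\tfrac\alpha2x^2+2\beta y^2\qquad(|x|,|y|\le r). \tag{15}
$$

Near the origin, $\psi$ is negative in a thin punctured cone around the $x$-axis. Outside that cone, $\partial_y\psi$ has the sign of $y$. Hence each point of $\overline O\cap\{\phi_z<c\}$ can be joined within $\{\phi_z<c\}$ to one of the points $w_0\pm\omega r$: first decrease $|y|$ to zero, then follow the axis.

Apply this to the first and last points at which the path in (14) meets $\partial O$. They are joined to different points $w_0\pm\omega r$, since otherwise we would obtain an admissible path in $\{\phi_z<c\}$. So there is an admissible path consisting of the segment between $w_0-\omega r$ and $w_0+\omega r$, traversed once, and two arcs on which $\max\phi_z<c$.

*Step 4: no cancellation.* Suppose that, along a subsequence, $|Q_N|\le e^{N(c-\delta)}$ on a fixed neighbourhood of $z$, for some $\delta>0$. Put

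$$
g_N(u)=P_N(w_0+\omega u)\,e^{-N(w_0+\omega u-z)^2/2-Nc},\qquad I_N(\lambda)=\int_{-r}^rg_N(x)\,e^{-\mathrm iN\lambda x}\,dx\quad(\lambda\in\mathbb R).
$$

Then $\frac1N\log|g_N|\to\psi$ in $L^1_{\rm loc}$. Below, $\rho$ and the $\delta_j$ are positive constants and $N$ is large.

Compute $e^{-Nc}Q_N(z-\mathrm i\bar\omega\lambda)$ along the path from Step 3. The segment contributes $I_N(\lambda)$ times a factor of modulus $\sqrt{N/2\pi}\,e^{O(N|\lambda|)}$. For small $\lambda$, the two arcs contribute an exponentially small amount. Therefore

$$
|I_N(\lambda)|\le e^{-N\delta_1}\qquad(|\lambda|\le\rho).
$$

Next let $|\lambda|\ge\rho$. Choose $0<h\le r$ with $2\beta h^2\le\min(\rho h/2,\ \alpha r^2/4)$. Replace $[-r,r]$ by the other three sides of a rectangle of height $h$, in the half-plane where $e^{-\mathrm iN\lambda u}$ decays. By (15) and (S2),

$$
|I_N(\lambda)|\le e^{o(N)}\Big(2r\,e^{-N|\lambda|h/2}+\frac{2e^{-N\alpha r^2/4}}{N|\lambda|}\Big)\le\frac{e^{-N\delta_2}}{|\lambda|}.
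$$

Plancherel's theorem now gives $\int_{-r}^r|g_N|^2dx\le e^{-2N\delta_3}$. By Jensen's inequality and (S3), the average of $\psi$ over $[-r',r']$ is at most $-\delta_3$ for every $0<r'\le r$. This contradicts the continuity of $\psi$ and $\psi(0)=0$.

*Conclusion.* Step 4 excludes the first alternative in (S1), along every subsequence. Let $\widetilde V$ be any subharmonic subsequential limit of $\frac1N\log|Q_N|$. If $\widetilde V(z)<V(z)$, then upper semicontinuity and (S2) give the bound assumed in Step 4. So $\widetilde V\ge V$ almost everywhere. With (13), $\widetilde V=V$ almost everywhere. $\square$

*Proof of Theorem 4.* Take $p_N$ monic, with roots $\lambda_j$, and choose $R$ with $\operatorname{supp}\mu_0\subset\{|w|<R\}$. Put

$$
P_N=p_N\Big/\prod_j\max(1,|\lambda_j|/R).
$$

Then $\frac1N\log|P_N(w)|\le\log(|w|+R)$. The map $\lambda\mapsto\log|\cdot-\lambda|-\log^+(|\lambda|/R)$ is continuous from the Riemann sphere to $L^1_{\rm loc}$. Hence $\frac1N\log|P_N|\to U_0$ in $L^1_{\rm loc}$.

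On polynomials and on finite sums of exponentials, the integral operator in Proposition 9 equals $e^{\partial^2/2N}$. Rescaling the variable by $\sqrt\tau$ gives the proposition at any time $\tau\neq0$.

*Additive flow.* By Proposition 9, $\frac1N\log|\mathcal H^+_\tau P_N|\to U_\tau$ in $L^1_{\rm loc}$, where $U_\tau$ is given by the stated minimax formula. Moreover

$$
U_\tau(z)=U_0(w)-\tfrac12\operatorname{Re}\big(\tau m_0(w)^2\big)\quad\text{for some }w\text{ with }T_\tau(w)=z. \tag{16}
$$

*Multiplicative flow.* We have $(N-j)(j+1)=\frac{(N+1)^2}4-(j-\frac{N-1}2)^2$. So the substitution $P\mapsto e^{-(N-1)x/2}P(e^x)$ turns $\mathcal H_\tau^\times$ into $e^{\tau(N+1)^2/8N}e^{-\tau\partial_x^2/2N}$.

Put $n(w)=wm_0(w)$. The new limiting potential is $U_0(e^x)-\frac12\operatorname{Re}x$, and the corresponding function $m$ is $n(e^x)-\frac12$. This is bounded and Lipschitz, because $m_0$ is Lipschitz and $n$ is holomorphic at infinity. Proposition 9 at time $-\tau$ gives $\frac1N\log|\mathcal H^\times_\tau P_N|\to U_\tau$ in $L^1_{\rm loc}(\mathbb C\setminus\{0\})$, where $U_\tau$ is determined by $\mu_0$ and $\tau$. Undoing the substitution gives

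$$
U_\tau(z)=U_0(w)+\tfrac12\operatorname{Re}\big(\tau\,n(w)^2\big)\quad\text{for some }w\text{ with }T_\tau(w)=z. \tag{17}
$$

By the maximum principle and (S1), the convergence holds in $L^1_{\rm loc}(\mathbb C)$.

*Proof of (a).* In both cases, for large $|z|$ the equation $T_\tau(w)=z$ has a unique solution, which is large and holomorphic in $z$. By (16) and (17), $U_\tau$ is harmonic near infinity and equals $\log|z|+o(1)$ there. So $\mu_\tau=\Delta U_\tau/2\pi$ is a compactly supported probability measure with potential $U_\tau$. Taking Laplacians proves (a).

*Proof of (b).* In the stated range of $\tau$, the map $T_\tau-\mathrm{id}$ has Lipschitz constant less than $1$. So $T_\tau$ is an orientation-preserving bi-Lipschitz homeomorphism, and $w=T_\tau^{-1}(z)$ is locally Lipschitz in $(z,\tau)$. Differentiating (16) and (17) gives, almost everywhere,

$$
dU_\tau=\operatorname{Re}\Big[m_0(w)\,dz+\tfrac12m_0(w)^2\,d\tau\Big],\qquad\text{respectively}\qquad dU_\tau=\operatorname{Re}\Big[\frac{n(w)}z\,dz-\tfrac12\big(n(w)^2-n(w)\big)d\tau\Big].
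$$

Here $n(w)/z=m_0(w)e^{-\tau(n(w)-1/2)}$. All the coefficients are continuous, and globally Lipschitz in $z$. Since $S=2U_\tau$, this proves the regularity statement and both differential equations.

Finally, let $m_\tau=\partial_zS$. For fixed $\tau$ we have $dm_\tau\wedge dz=2\pi\mathrm i\,\mu_\tau$. The pull-back of this form under $T_\tau$ is

$$
dm_0\wedge(dw-\tau\,dm_0),\qquad\text{respectively}\qquad dn\wedge\Big(\frac{dw}w+\tau\,dn\Big).
$$

Both equal $dm_0\wedge dw=2\pi\mathrm i\,\mu_0$. The change of variables formula for bi-Lipschitz maps gives $\mu_\tau=(T_\tau)_*\mu_0$. $\square$
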